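# $k$-MST and Prize-Collecting Steiner Tree: A 1.37 Approximation

Claude

*Autonomous unpublished manuscript*

## Abstract

The $k$-MST problem asks for a cheapest tree on $k$ vertices of a weighted graph. Its Lagrangian relaxation is Prize-Collecting Steiner Tree (PCST), in which a vertex may be left out for a penalty.

Both problems inherit a factor of 2 from the algorithm of Goemans and Williamson. For PCST this factor has been lowered to 1.7994, but the improvements also lose on the penalties, so they do not carry over to $k$-MST. Garg's 2-approximation has been the best published result for $k$-MST since 2005.

In this paper, we give a randomized polynomial-time $(1+1/e+\varepsilon)$-approximation for $k$-MST and its quota version. We obtain the same factor for PCST with no loss on the penalties. The factor $1+1/e<1.368$ is below the ratio $\ln 4$ known for the special case of Steiner Tree.

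## 1 Introduction

In the Steiner Tree problem, a given set of terminals must be connected at minimum cost. A minimum spanning tree gives a 2-approximation. A long line of work, including that of Robins and Zelikovsky [19], led to the ratio $\ln 4+\varepsilon$ of Byrka, Grandoni, Rothvoß and Sanità [9].

Much less is known when the algorithm must also choose the vertices to connect. Let $G=(V,E)$ have edge costs $c\ge0$ and a root $r$. All solutions below are trees containing $r$; the unrooted versions follow by trying every root. In *Quota Tree* [17], vertices have nonnegative integer weights $w$, and we want a cheapest tree of weight at least $k$. Unit weights give $k$-MST, and weights in $\{0,1\}$ include Steiner Tree. In PCST, vertices have penalties $\pi\ge0$, and we minimize $c(T)+\pi(V\setminus V(T))$. A PCST algorithm is a *Lagrangian multiplier preserving* (LMP) $\gamma$-approximation if
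$$c(T)+\gamma\,\pi(V\setminus V(T))\le\gamma\cdot\mathrm{OPT}.$$
Known approaches to $k$-MST rely on this stronger guarantee [11].

For PCST, the 3-approximation of Bienstock, Goemans, Simchi-Levi and Williamson [6] was followed by the LMP 2-approximation of Goemans and Williamson [16]. Archer, Bateni, Hajiaghayi and Karloff [3] reached 1.9672, and Ahmadi, Gholami, Hajiaghayi, Jabbarzade and Mahdavi [1] reached 1.7994. Neither of these two guarantees is LMP.

The $k$-MST problem was studied by Ravi et al. [18] and received its first constant factor from Blum, Ravi and Vempala [7]. The factor fell to 3 [14], to $2+\varepsilon$ [4], and in 2005 to 2 [15]; see [8] for a recent account.

We prove two results, for every fixed $\varepsilon>0$.

- PCST has an LMP $(1+1/e+\varepsilon)$-approximation (Theorem 10).
- Quota Tree, and hence $k$-MST, has a $(1+1/e+\varepsilon)$-approximation that meets the quota exactly as required (Theorem 15). This is our main result.

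Both algorithms are randomized, run in polynomial time and succeed with high probability. The exponent of the running time depends heavily on $\varepsilon$.

### 1.1 Contribution Overview

We treat penalties as prizes and maximize prize minus cost.

**Goemans and Williamson algorithm on a tree.** Suppose some vertices of a fixed tree are already connected. We prove two linear lower bounds on the profit available from the others. One is good when most vertices are unconnected, and the other when few are. Switching between them produces the constant $1+1/e$.

**The multiscale algorithm.** We work through $O(\log n)$ distance scales. At each scale we repeatedly solve a packing LP over trees with a bounded number of terminals and buy a random sample. The resulting clusters keep their surplus as a prize for the next scale. The remaining vertices are folded into new edges, which a later tree can use to collect them. A final pass unpacks these edges.

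**Reaching the quota.** Binary search on a multiplier gives two executions, one tending to return too few vertices and the other enough. We never combine their outputs directly. Instead we bring the executions together one stage at a time, until they are nearly identical. A stage loses an amount proportional to its scale, so the losses form a geometric series.

**Earlier ideas.** Re-solving an LP after sampling from it comes from [9], guessing a net of the optimum from [4], and shifting from [5]. The distinction between moats that cut one edge and several edges of the optimum is used in [1]. The advantage of paths over trees in moat growing is exploited in [10]. Walking between two executions was developed for $k$-median by Ahmadian, Norouzi-Fard, Svensson and Ward [2], who also walk between maximal independent sets. It was combined with logarithmically many stages by Cohen-Addad, Grandoni, Lee, Schwiegelshohn and Svensson [12]. Section 4 follows their plan, adapted to a randomized algorithm for trees.

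**Outline.** Section 2 proves the inequality for a single tree. Section 3 presents the LMP algorithm, and Section 4 converts it to the quota problem. Section 5 explains informally why the ingredients are needed.

### 1.2 Preliminaries

For a subgraph $F$, we write $\pi(F)$ for the prize of its vertices and $\operatorname{len}(F)$ for its total length. Let $x^+=\max(x,0)$. Assume $1/\varepsilon\ge100$ is an integer, and set
$$\alpha=1+\tfrac1e,\quad \beta=\tfrac{\alpha}{1-5\varepsilon},\quad S=2^{1/\varepsilon^2},\quad m=\tfrac{100S}{\varepsilon},\quad \Theta=\lceil\ln m\rceil,\quad \delta=\tfrac1{2m^3\Theta},\quad R=\tfrac\Theta\delta,\quad \nu=\tfrac{20m}\varepsilon .$$
A large constant $K$ and a small constant $\kappa$, depending only on $\varepsilon$, are chosen at the end, in this order. The notation $O_\varepsilon(\cdot)$ hides factors that depend on $\varepsilon$ but not on $K$, $\kappa$ or the input.

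Let $T^*$ be the tree we compare against. We assume $c(T^*)>0$, since the zero-cost component of $r$ can be tried separately. We make polynomially many guesses.

1. Guess a power of two $c^*\in[c(T^*),2c(T^*)]$ and a shift $i_0\in\{0,\dots,1/\varepsilon^2-1\}$. Let $\bar\tau=\kappa2^{-i_0}c^*$.
2. Delete edges costing more than $c^*$. Subdivide the others into edges of cost at most $\bar\tau/10$, giving new vertices zero weight and prize.
3. Guess a *net* $N\subseteq V(T^*)$ with $r\in N$, such that every vertex of $T^*$ is within $\bar\tau/10$ of $N$. A maximal $\bar\tau/10$-separated set in $T^*$ works and has constant size.
4. Delete all vertices farther than $\bar\tau/10$ from $N$.

The remaining graph $G_0$ is connected and contains $T^*$. Let it have $n$ vertices, and from now on let $V$ denote its vertex set. Let $J=O(\log n)$ be least with $S^J\ge n$, and put
$$\tau_j=\bar\tau S^{j-J},\qquad h_j=\varepsilon\tau_j,\qquad \sigma_j=\varepsilon\tau_j/S=100\tau_j/m,\qquad K_j=K2^{J-j}.$$
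We drop the index $j$ from $\tau,h,\sigma$ within a phase. The initial prizes are $\pi_0(v)=\pi(v)+\sigma_0$, with an extra $\Lambda=3n\bar\tau$ on each vertex of $N$. Note that $n\sigma_0\le\bar\tau$.

## 2 Goemans and Williamson Algorithm on a Tree

Let $P$ be a rooted tree of total length $c$, with prizes $p\ge0$ on its non-root vertices. Given a set $A$ of non-root vertices, call every vertex outside $A$ a *source*. The *profit* of a subforest is the prize of its vertices in $A$ minus its length. Let $\operatorname{gain}(A)$ be the largest profit of a subforest in which every component contains a source.

**Lemma 1.** There are vectors $0\le s^1,s^2\le p$ and a number $b$ such that, for every $A$,
$$\operatorname{gain}(A)\ge s^1(A)\qquad\text{and}\qquad\operatorname{gain}(A)\ge s^2(A)-b,$$
and such that
$$\tfrac1e\,s^1(P)+\bigl(1-\tfrac1e\bigr)s^2(P)-b\ \ge\ p(P)-\alpha c .$$

*Proof.* By continuity we may assume all lengths are positive. We view edges as segments and allow forests to end inside edges, since dangling parts can be deleted.

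*The first vector.* Start with $s=p$, and with each vertex as its own *moat*. A moat $M$ is *live* if it avoids the root and $s(M)>0$. A live moat grows at unit speed in every direction leaving it, and merges with any moat it touches. The *radius* of a moat is the last time at which some part of it was growing, and is initially 0.

A live moat with only one outgoing direction is *pendant*. It contains everything below its top point. At time $t$, a live moat *pays* by lowering $s$ on its vertices at total rate 2, with one exception: a pendant moat pays nothing while
$$p(M)-s(M)>\operatorname{len}(M)+t .$$

Fix $A$. We claim the following for every moat $M$ of radius $\rho$ and every list $Q$ of $q$ boundary points of $M$, repetitions allowed.

- (i) If $M$ has a source, some forest in $M$ contains $Q$, has a source in each component, and has profit at least $s(A\cap M)-\rho q$.
- (ii) If $M$ has no source and $q\ge1$, some subtree of $M$ contains $Q$ and has profit at least $s(M)+2\rho-\rho q$.

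Both statements hold initially. Growing for time $dt$ lengthens the forest by at most $q\,dt$. This preserves (i), and it preserves (ii) while the moat pays. For a pendant moat that is not paying, $M$ itself has profit $p(M)-\operatorname{len}(M)\ge s(M)+t$, which gives (ii).

Now let $M_1$ and $M_2$ merge at a point $z$ at time $t$. If both have sources, take the union of their forests. Otherwise let $M_1$ be the one with a source or, if neither has one, one with radius $t$. Let $\rho_2$ be the radius of $M_2$, and let $q_2$ points of $Q$ lie in $M_2$. Either $\rho_2=t$ or $s(M_2)=0$.

If $\rho_2<t$ and $q_2=0$, ignore $M_2$. In all other cases add $z$ to the lists of both moats. This lowers the bound for $M_1$ by at most $t$, while $M_2$ contributes
$$s(M_2)+\rho_2-\rho_2q_2\ \ge\ s(M_2)+t-tq_2 .$$
The sum is the required bound, so the claim holds throughout.

Let $s^1$ be the final vector. It vanishes outside the root's moat, so (i) with $q=0$ gives $\operatorname{gain}(A)\ge s^1(A)$.

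*The total payment.* Consider each moat at the end of a time interval in which it is pendant and paying. Any two of these moats are nested or disjoint. Let $M_1,\dots,M_l$ be the maximal ones, occurring at times $t_1,\dots,t_l$. Up to time $t_i$, the vertices of $M_i$ have paid at most $\operatorname{len}(M_i)+t_i$.

Every other payment is made by a moat with at least two outgoing directions. Such a moat covers new length outside the $M_i$ at least as fast as it pays. So the total payment is at most $c+\sum_it_i$.

Each $M_i$ has a vertex whose moat was live at all times before $t_i$. That moat was always advancing along the path from this vertex to the top of $M_i$, so the path has length at least $t_i$. Let $L$ be the total length of these $l$ paths. Then
$$s^1(P)\ge p(P)-c-L.$$

*The second vector.* Buy everything outside the $l$ paths, at cost $b=c-L$. This connects the top of each path, and each vertex outside the $M_i$, to the root. Put $s^2=p$ outside the $M_i$.

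On each path, contract every bought subtree into the point where it hangs. Such a point is a source if it contains one, and the top of the path is also a source. Scan the path downwards, charging each bit of length to the nearest point below it that has prize left, if there is one. Let $s^2$ be the prize that remains. Then $s^2(P)\ge p(P)-L$.

Given $A$, extend each source downwards to the last point that has prize left and lies before the next source. The length bought was charged to the points it connects, and the points left out have $s^2=0$. Discarding bought pieces that remain unconnected shows $\operatorname{gain}(A)\ge s^2(A)-b$.

Finally,
$$\tfrac1e(p(P)-c-L)+\bigl(1-\tfrac1e\bigr)(p(P)-L)-(c-L)=p(P)-\alpha c.\qquad\blacksquare$$

## 3 The Multiscale Algorithm

An *instance of level $j$* is a multigraph $G_j$ on $V$ with prizes $\pi_j$. Let $d_j$ be its shortest-path distance, and let $\operatorname{St}(Y)$ be the least length of a tree in $G_j$ containing $Y$. For sets of bounded size, $\operatorname{St}$ can be computed in polynomial time [13]. Ties are broken by fixed rules throughout.

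> **Algorithm 1.**
> 1. For $j=0,\dots,J$ (*phase $j$*): run $R$ rounds on $(G_j,\pi_j)$, then build $(G_{j+1},\pi_{j+1})$.
> 2. Let $F$ be the component of $r$ in the zero-length edges of $G_{J+1}$.
> 3. For $j=J,\dots,0$: form the plan of $F$, and replace $F$ by the subgraph of $G_j$ recovered from it.
> 4. Return a spanning tree of $F$, with dangling subdivision vertices removed.

**Rounds.** Let $\hat\pi=\min(\pi_j,\tau)$. At the start of a phase every vertex is uncovered. A *column* is a nonempty set $Y$ of at most $m$ uncovered vertices of positive prize. Its price is
$$g(Y)=\min\Bigl\{\tau+\operatorname{St}(Y),\ \min_{u\text{ covered}}\operatorname{St}(Y\cup\{u\})\Bigr\}.$$
In the first option $\tau$ is a *fee*, and in the second $u$ is an *anchor*. A round finds optimal solutions $z$ and $s$ of the dual pair
$$\max\Bigl\{\sum_Yz_Y(\hat\pi(Y)-g(Y)):\ \sum_{Y\ni v}z_Y\le1\ \ \forall v,\ z\ge0\Bigr\},$$
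$$\min\Bigl\{\sum_vs_v:\ s(Y)\ge\hat\pi(Y)-g(Y)\ \ \forall Y,\ s\ge0\Bigr\}.$$
Each column is sampled independently with probability $\delta z_Y$. A sampled column is *bought* if it meets no other sampled column.

A purchase records a tree attaining the price, and its *cost* is the length of that tree. Each $v\in Y$ becomes covered and receives the *credit* $s_v$. By complementary slackness, every purchase satisfies
$$\text{cost}+\text{fee, if any}+s(Y)=\hat\pi(Y).\tag{1}$$
Comparing this with the dual constraint for $Y\setminus\{v\}$ shows that $s_v\le\tau$. Moreover, for each uncovered $v$,
$$\Pr[v\text{ becomes covered}]\le\delta,\qquad\text{and this probability is at least }\delta(1-m\delta)\text{ if }s_v>0.\tag{2}$$

**The next instance.** Each purchase joins the vertices of $Y$ and its anchor. This partitions $V$ into *components*. A component is *active* if it has a purchase or a vertex of prize more than $\tau$. The other components are single vertices, called *dust*.

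The *bank* of $v$ is $(\pi_j(v)-\tau)^+$ plus its credit. The first vertex of each active component $C$ receives the prize
$$\pi_{j+1}=\operatorname{bank}(C)+\varepsilon\tau=\operatorname{bank}(C)+\sigma_{j+1},$$
and all other vertices receive 0. The graph $G_{j+1}$ consists of $G_j$ and all edges of the following kinds.

- A *cluster edge* has length 0 and joins two vertices of the same component.
- A *road* is given by a spine $y_0,\dots,y_{l+1}\in V$ with $l\ge0$, and by disjoint nonempty sets of dust $D_1,\dots,D_l$ with at most $m$ vertices in all. Every vertex of $D_i$ must be within distance $h$ of $y_i$. Put $\gamma_i=\pi_j(D_i)-\operatorname{St}(D_i\cup\{y_i\})$. The road joins $y_0$ to $y_{l+1}$. Its length is $2h$ plus the largest sum of consecutive terms of
$$d_j(y_0,y_1),\ -\gamma_1,\ d_j(y_1,y_2),\ \dots,\ -\gamma_l,\ d_j(y_l,y_{l+1}).$$
- If both ends of a road lie in active components, we add a copy called a *bridge*. Its length is discounted by $(1-\varepsilon)\tau$, but not below 0. We count bridges among the roads.

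The *material* of a road consists of shortest paths along its spine, optimal trees for the sets $D_i\cup\{y_i\}$, and a shortest path, called a *tether*, from each vertex of $D_i$ to $y_i$. The material has length at most that of the road plus $3m\tau$.

**Plans and recovery.** Let $F\ni r$ be a connected subgraph of $G_{j+1}$. Its *plan* is obtained by deleting its cluster edges and adding the trees of all purchases in components that meet $F$. More generally, a plan is any connected graph $H\ni r$ made of *plain* edges, meaning edges of $G_j$, and roads of this level. Its *blocks* are the connected components of its plain edges, including isolated vertices. Let $\operatorname{br}(H)$ be the number of blocks that contain an end of a bridge.

The recovery keeps the plain edges and buys material of the roads. It marks blocks as *finished* and dust as *used*.

A *move* follows a road from a finished block to an unfinished block, its *head*. Say it goes from $y_0$ to $y_{l+1}$. Let $i$ be the last index such that $D_i$ has a used vertex, with $i=0$ if there is none. The move buys the tether of such a vertex when $i>0$, the spine from $y_i$ onwards, and the trees of $D_{i+1},\dots,D_l$. Its *footprint* consists of the head, which becomes finished, and the vertices of $D_{i+1},\dots,D_l$, which become used. A *batch* is a set of moves with disjoint footprints.

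For a plan with $n_b$ blocks, the recovery has the following stages.

1. *Open*, that is, declare finished, at most $1+n_b/\nu$ blocks, so that every block is within $\nu$ roads of an opened one. To do this, take a rooted spanning tree on the blocks and open its root and the smallest class of depths modulo $\nu$.
2. Perform a maximal batch, $\nu(m+1)$ times.
3. While the graph is disconnected, buy all the material of a road whose ends lie in different pieces.

Give each road the weight one plus its number of unused dust vertices. The *lag* is the largest weighted distance from the finished blocks to a block. After stage 1 it is at most $\nu(m+1)$.

A maximal batch lowers a positive lag by at least 1. Indeed, on a shortest path to an unfinished block, the first road either has its head finished or loses an unused vertex. So stage 2 finishes all blocks. Everything bought is connected to an opened block, so stage 3 buys fewer roads than there are opened blocks.

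### 3.1 Analysis

We first show that unpacking preserves value. The statements include slack that Section 4 will need.

**Definition 2 (Sound level).** Level $j$ is *sound* if there are nonnegative vectors with $\pi_j+\xi=\pi^\circ+\pi^{\mathrm d}$ and $\xi(V)=O_\varepsilon(\tau)$ such that:

- (S1) Each road counts a dust vertex $v$ with prize at most $\min(\tau,\pi^{\mathrm d}(v))$.
- (S2) Each component $C$ satisfies $\operatorname{cost}(C)+\pi_{j+1}(C)+(1-\varepsilon)\tau\cdot[C\text{ contains an end of a bridge}]\le\pi^\circ(C)$.
- (S3) Each purchase costs at most $m\tau$, and any set of purchases costs at most the total $\pi^\circ$ of the vertices it covers.

For plans $H\subseteq H'$, the *margin* is
$$\operatorname{mar}(H,H')=\pi^\circ(H)-\operatorname{len}(H')-(1-\varepsilon)\tau\operatorname{br}(H').$$

Every level of Algorithm 1 is sound with $\xi=0$. Take $\pi^{\mathrm d}=\pi_j$ on dust and $\pi^\circ=\pi_j$ elsewhere. The first purchase in a component pays a fee, so (1) gives
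$$\operatorname{cost}(C)+\operatorname{bank}(C)+\tau\le\pi_j(C)$$
for every active $C$. This is (S2), and (S3) also follows from (1).

Each component meeting $F$ lies within one block of the plan $H$ of $F$. Hence (S2) gives
$$\operatorname{mar}(H,H)\ge\pi_{j+1}(F)-\operatorname{len}(F).\tag{3}$$

**Lemma 3.** Let level $j$ be sound, let $H\subseteq H'$ be plans, and let $o=2n_b/\nu+O_\varepsilon(1)$, where $H'$ has $n_b$ blocks. Let $\mathcal M$ be a set of at least $n_b-o$ moves on distinct roads, with disjoint footprints. Suppose $F^+$ consists of the plain edges of $H'$, what these moves buy, and further material of at most $2o$ roads. If $F\subseteq F^+$ contains the vertices of $H$ and the dust used by $\mathcal M$, then
$$\pi_j(F)-\operatorname{len}(F^+)\ge\operatorname{mar}(H,H')-O_\varepsilon(\tau).$$

*Proof.* A move costs at most the undiscounted length of its road, minus $h$, plus the $\pi^{\mathrm d}$ of the dust it uses. Heads are distinct, so at most $\operatorname{br}(H')$ moves follow bridges. Each road with further material adds at most $4m\tau$ to this account. Writing $D$ for the dust used by $\mathcal M$,
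$$\operatorname{len}(F^+)\le\operatorname{len}(H')+(1-\varepsilon)\tau\operatorname{br}(H')+\pi^{\mathrm d}(D)-h(n_b-o)+8m\tau o .$$
By the choice of $\nu$, the last two terms sum to at most $O_\varepsilon(\tau)$. Finally, $\pi_j(F)\ge\pi^\circ(H)+\pi^{\mathrm d}(D)-\xi(V)$. $\blacksquare$

By (3) and Lemma 3, unpacking a sound level lowers prize minus length by at most $O_\varepsilon(\tau_j)$.

We now follow $T^*$ through the phases. Hang it from a prizeless copy of $r$ by an edge of length 0, and split it into paths. The first is a longest downward path from the top. Each remaining branch is split in the same way, starting at the vertex where it hangs. A path is no longer than its parent path, and its length is the depth of its branch.

A path is *long in phase $j$* if it is the first path or has length more than $h_j/2$. Let $n_j$ be the number of long paths. Let $T_0=T^*$, and let $T_{j+1}$ be the union of the paths that are long in phase $j$.

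**Definition 4 (Witness).** A *witness* for an instance of level $j$ consists of:

- a set of *nodes* of $T_j$, including both ends of each of its paths;
- for each node $x$, a location $\operatorname{loc}(x)\in V$ with $d_j(x,\operatorname{loc}(x))\le h/4$;
- for consecutive nodes $x,y$ of a path, a length $\ell(xy)\ge d_j(\operatorname{loc}(x),\operatorname{loc}(y))$;
- a set $I\subseteq V$ of *items*, where each $v\in I$ has a claim $q_v\in[\sigma,\pi_j(v)]$ and is assigned to a node $x$ with $d_j(v,\operatorname{loc}(x))=0$.

Its *value* is $\Phi=\sum_{v\in I}(q_v-\sigma)-\beta\ell$, where $\ell$ is its total length.

A witness stays valid if edges are added or prizes increase. At level 0, $T^*$ itself is a witness of value
$$\Phi_0=\pi(T^*)+\Lambda|N|-\beta c(T^*).$$

Fix a phase and a witness, and put $p_v=\min(q_v,\tau)-\sigma/2$. Then
$$\sum_{v\in I}(q_v-\tau)^++p(I)-\beta\ell=\Phi+\sigma|I|/2.\tag{4}$$
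The last term will pay for several small errors.

Let $x_0,\dots,x_l$ be the nodes of a long path, from the top. For $i\ge1$, the *hair* of $x=x_i$ consists of $x$ and the branches at $x$ that begin with a path that is not long. Each item belongs to exactly one hair. An item in the hair of $x$ is within $3h/4$ of $x$ and within $h$ of $\operatorname{loc}(x)$.

Let $Z_x\ni x$ be a subtree of the hair that maximizes $a_x=p(Z_x)/\beta-\ell(Z_x)$. The *sequence* of the path is
$$\ell(x_0x_1),\ -a_{x_1},\ \ell(x_1x_2),\ \dots,\ -a_{x_l}.$$
Put $\tau'=(1-5\varepsilon)\tau$, so that $\beta\tau'=\alpha\tau$. Choose disjoint intervals of the sequence, called *gaps*, to maximize $\sum_{\text{gaps}}(\text{sum of the gap}-\tau')$. Let $\Gamma$ be the total of these maxima over all long paths.

Each maximal interval outside the gaps gives a *piece*. This is the tree formed by the edges of the interval and the trees $Z_x$ of its terms $-a_x$.

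**Lemma 5.** There are $s^1,s^2\in[0,\tau]^I$ and $b$, depending only on the witness, with
$$\tfrac1es^1(I)+\bigl(1-\tfrac1e\bigr)s^2(I)-b\ \ge\ p(I)-\beta\ell+\beta\Gamma-2\tau n_j$$
and with the following property. In every round, the dual solution $s$ and the set $A$ of uncovered items satisfy $s(A)\ge s^1(A)$ and $s(A)\ge s^2(A)-b$.

*Proof.* In each piece $P$, attach the items as leaves by edges of length 0, and attach an artificial root by an edge of length $\tau$. Apply Lemma 1 and add up the results, with $s^1=s^2=0$ outside the pieces. Each piece contributes at least $p(P)-\beta\ell(P)-\alpha\tau$.

Now $p(P)-\beta\ell(P)$ is $-\beta$ times the sum of its interval. Also, $-\beta$ times the sum of all sequences is at least $p(I)-\beta\ell$. So if there are $q$ gaps in all,
$$\sum_P\bigl(p(P)-\beta\ell(P)\bigr)\ge p(I)-\beta\ell+\beta\Gamma+q\beta\tau'.$$
There are at most $q+n_j$ pieces, and $\beta\tau'=\alpha\tau\le2\tau$. This proves the first claim.

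For the second claim, let the sources be the covered items and the artificial roots. Consider a component of an optimal forest in the definition of gain, and let $X$ be its set of uncovered items. Root it at a source and make it binary. Repeatedly cut off a minimal rooted subtree that holds more than $m/2$ items of $X$. Each part holds at most $m$ of them, and at most $2|X|/m$ parts are cut off.

The items of a cut-off part form a column whose price is at most the part's length plus $\tau$. The items of the remaining part, if any, form a column whose price is at most its length. Dual feasibility gives
$$s(X)\ge\hat\pi(X)-2|X|\tau/m-\text{length}\ge p(X)-\text{length}.$$
Summing over components and pieces shows that $s(A)$ is at least the total gain. Lemma 1 finishes the proof. $\blacksquare$

For round $t=0,\dots,R-1$, let $(s^{(t)},b^{(t)})$ be $(s^2,b)$ if $t<1/\delta$, and $(s^1,0)$ otherwise. Define $\psi_v(R)=0$ and
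$$\psi_v(t)=\delta s^{(t)}_v+(1-\delta)\psi_v(t+1).$$
The potential after $t$ rounds is
$$\Psi_t=\sum_{v\in I\text{ covered}}(\text{first credit of }v)+\sum_{v\in I\text{ uncovered}}\psi_v(t)-\delta\sum_{t'\ge t}b^{(t')}.$$
We have $1/e-\delta\le(1-\delta)^{1/\delta}\le1/e$ and $(1-\delta)^R\le1/m$. So Lemma 5 gives
$$\Psi_0\ge p(I)-\beta\ell+\beta\Gamma-2\tau n_j-\sigma|I|/50.\tag{5}$$

The next lemma is a routine variance bound, proved in the appendix.

**Lemma 6.** Sample one or two rounds independently, and give every column an independent uniform time in $[0,1]$. Let $X=\sum_Yx_Y\mathbf 1[E_Y]$, where $|x_Y|\le\tau|Y\cap I|$. Suppose that $E_Y$ implies that $Y$ is bought in its round. Suppose also that $E_Y$ is determined by the time of $Y$ and by which columns meeting $Y$ are sampled. Then
$$\Pr\bigl[|X-\mathbb EX|>\delta^2\tau|I|+K_j\tau\bigr]=O_\varepsilon(1/K_j).$$

**Lemma 7.** The expected change of $\Psi$ in a round is at least $-m\delta^2\tau|I|$. With probability $1-O_\varepsilon(1/K_j)$, the change is at least $-\sigma|I|/(10R)-K_j\tau$.

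*Proof.* Put $\varphi(Y)=\sum_{v\in Y\cap A}(s_v-\psi_v(t+1))$, so that $|\varphi(Y)|\le\tau|Y\cap I|$. The change of $\Psi$ is
$$\sum_{Y\text{ bought}}\varphi(Y)+\delta\sum_{v\in A}\psi_v(t+1)-\delta\bigl(s^{(t)}(A)-b^{(t)}\bigr).$$
By (2) and Lemma 5, its expectation is at least
$$\delta(1-m\delta)s(A)-\delta\bigl(s^{(t)}(A)-b^{(t)}\bigr)\ge-m\delta^2\tau|I|.$$
The second claim follows from Lemma 6, since $\sigma/(10R)=20m^2\delta^2\tau$. $\blacksquare$

**Lemma 8.** If $\Psi_R\ge\Psi_0-\sigma|I|/10-\Delta$, then $(G_{j+1},\pi_{j+1})$ has a witness of value at least $\Phi-10\tau n_j-\Delta$.

*Proof.* Call a node of a long path *tied* if its hair has an item in an active component. Keep the tied nodes and the ends of all long paths. Scanning each path downwards, keep further nodes greedily so that at most $m$ items lie in hairs strictly between consecutive kept nodes. At most $|I|/m$ further nodes are needed.

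Move the location of each tied node to an active item of its hair. This is allowed because $3h_j/4\le h_{j+1}/4$. Two active items in one hair are within distance $2h$, so a bridge without dust joins them at length 0.

Therefore each active component containing an item is at $d_{j+1}$-distance 0 from the location of a tied node. Make its first vertex a new item there, claiming its whole prize. These items contribute at least $\sum_{v\in I}(q_v-\tau)^++\Psi_R$ to the new value.

Now take consecutive kept nodes $x,y$. Let $W$ be the largest sum of an interval of the sequence strictly between them. All items between them are dust. Form a road between the new locations of $x$ and $y$, using the items of the intermediate trees $Z_{x'}$ as its dust sets and skipping nodes that have none.

Each $\gamma_i$ is at least the corresponding $a_{x'}$, and each end has moved by at most $h$. So the road has length at most
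$$W+4h\le(W-\tau')^++\tau.$$
If both ends are tied, the corresponding bridge has length at most $(W-\tau')^+$. Use these bounds as the new lengths.

The intervals attaining the values $W$ are disjoint, so $\sum(W-\tau')^+\le\Gamma$. The extra $\tau$ is incurred at most $4n_j+2|I|/m$ times: at the ends of long paths, on both sides of a node where another long path starts, and on both sides of the further nodes. Since $\beta\le2$, the new value is at least
$$\sum_{v\in I}(q_v-\tau)^++\Psi_R-\beta\Gamma-8\tau n_j-\sigma|I|/25.$$
Now apply (5) and (4), and note that $\frac1{50}+\frac1{10}+\frac1{25}<\frac12$. $\blacksquare$

**Lemma 9.** The graph $F$ in step 2 of Algorithm 1 contains every vertex of positive prize $\pi_{J+1}$.

*Proof.* In phase $j$, the total prize at distance 0 from a net vertex drops by at most $n\tau_j$, because all prize above $\tau_j$ is banked. So at level $J$ this total is at least $2n\bar\tau$. Hence each net vertex is at distance 0 from an active vertex in phase $J$.

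Every vertex thus has an active proxy within $\bar\tau/10$, and the proxy of $r$ can be taken at distance 0. Adjacent vertices of $G_0$ have proxies within $3\bar\tau/10$ of each other. Active vertices this close are joined by a bridge of length 0. Since $G_0$ is connected, all active vertices are at $d_{J+1}$-distance 0 from $r$. $\blacksquare$

### 3.2 Finding the Approximation Factor

A path of length $x$, other than the first, is long only when $\tau_j<2x/\varepsilon$. As $j$ and the shift $i_0$ vary, the numbers $\tau_j$ are distinct power-of-two multiples of $\kappa c^*$. Those below $2x/\varepsilon$ therefore sum to at most $4x/\varepsilon$. Averaging over the $1/\varepsilon^2$ shifts, some shift satisfies
$$\sum_j10\tau_jn_j\le40\varepsilon\,c(T^*)+20\bar\tau.\tag{6}$$
This shift depends only on $T^*$ and the constants, and not on the execution. We also have $\sum_jK_j\tau_j=O(K\bar\tau)$ and $\sum_j1/K_j=O(1/K)$.

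**Theorem 10.** For every fixed $\varepsilon>0$, PCST has a randomized polynomial-time LMP $(1+1/e+\varepsilon)$-approximation.

*Proof.* Make the right guesses. For large $K$, the bound of Lemma 7 holds in all rounds with probability at least $0.9$. Lemmas 8 and 9 and inequality (6) then give
$$\pi_{J+1}(F)\ge\Phi_0-40\varepsilon\,c(T^*)-O_\varepsilon(K\bar\tau),$$
and $F$ has length 0. Unpacking loses $O_\varepsilon(\bar\tau)$ more. For small $\kappa$, the output $T$ therefore satisfies
$$\pi(T)-c(T)\ge\pi(T^*)-(\beta+41\varepsilon)\,c(T^*).\tag{7}$$
There are $O(\log n)$ phases, each with a constant number of LPs of polynomial size.

Now run the algorithm with prizes $(\beta+41\varepsilon)\pi$, and take $T^*$ to be an optimal PCST solution. Then (7) is the LMP inequality. Repeat, keep the tree with the best prize minus cost, and rescale $\varepsilon$. $\blacksquare$

## 4 Reaching the Quota

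Let $T^*$ be an optimal Quota Tree solution. We use prizes $\pi(v)=\lambda_vw(v)$, with nearly equal multipliers $\lambda_v$.

A *state* is a snapshot of Algorithm 1, including all purchases so far. The algorithm can be continued from every state constructed below, even one that no ordinary run produces. Let $f(x)$ be the probability that the continuation from $x$ returns weight at least $k$. We can estimate $f(x)$ by sampling.

Two states at the same stage *straddle* if one has $f\le3/4$ and the other has $f\ge1/4$, with these roles designated. For each stage we define when two states are *neighbors*. A *chain* is a sequence in which consecutive states are neighbors, in either order.

We maintain a straddling pair of neighbors. To advance it, we advance both states, join the results by a chain, and use binary search to find a new straddling pair. A chain may be exponentially long, but any of its members can be computed in polynomial time.

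### 4.1 Walking Through the Phases

In phase $j$, an ordered pair $(x,x')$ is a pair of neighbors if one of the following holds.

- (a) The state $x'$ is $x$ with one more purchase in the current phase.
- (b) The states have the same prizes and the same purchases in the current phase, and $G_j\subseteq G'_j$. In earlier phases, $x'$ has the purchases of $x$ and at most one more.
- (c) The states agree except that their prizes differ on at most $m+1$ vertices, by at most $\tau_j$ in total.

The pair is *valid* if the following hold.

- All completed levels of both states are sound.
- Their instances have a common witness of value at least $\Phi_0-\sum_{i<j}\bigl(10\tau_in_i+O_\varepsilon(K_i\tau_i)\bigr)$.
- After $t$ rounds, the potential of this witness is at least $\Psi_0-t\bigl(\sigma|I|/(10R)+O_\varepsilon(K_j\tau)\bigr)$ in both states.

**Lemma 11.** Let $(x,x')$ be valid, and let $\omega$ and $\omega'$ be the purchases of independent rounds from $x$ and $x'$. There is a chain from $x+\omega$ to $x'+\omega'$ whose consecutive pairs are all valid with probability $1-O_\varepsilon(1/K_j)$.

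*Proof.* The purchases in $\omega$ can also be added to $x'$, with their original credits. Their trees lie in $G_j'$, and their anchors are covered in $x'$. At most $m$ vertices become covered a second time.

Let $\omega_0$ consist of the members of $\omega$ that meet no column sampled for $\omega'$. Give each column a uniform time in $[0,1]$. The chain is as follows.

1. Pass from $x+\omega$ to $x'+\omega$. These are neighbors of the same kind as $(x,x')$.
2. Remove the members of $\omega\setminus\omega_0$ one at a time.
3. In order of time, remove the members of $\omega_0$ and add those of $\omega'$.

All links after the first are of kind (a). No anchor depends on a purchase of the current round, so the removals are harmless.

Define $\varphi$ as in Lemma 7, using the uncovered items of $x'$. These differ from the uncovered items of $x$ in at most $m$ vertices. So under either $\omega$ or $\omega'$, the expected change in the potential of $x'$ is at least $-m\delta^2\tau|I|-O(m\tau)$.

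For $\theta\in\{0,\delta,2\delta,\dots,1\}$, let $X_\theta$ be the sum of $\varphi$ over the members of $\omega$ with time above $\theta$ and the members of $\omega'$ with time at most $\theta$. Its mean is a convex combination of the means for $\omega$ and $\omega'$. The sum of $\varphi$ in any state of the chain after the first differs from some $X_\theta$ by at most the total of two quantities:

- the sum of $|\varphi|$ over $\omega\setminus\omega_0$, which has mean at most $m\delta^2\tau|I|$;
- the sum of $|\varphi|$ over purchases with times in one grid cell, which has mean at most $2\delta^2\tau|I|$.

Apply Lemma 6 to these $O(1/\delta)$ sums. With the stated probability, the potential drops by at most $(2m+5)\delta^2\tau|I|+O_\varepsilon(K_j\tau)$ everywhere along the chain. This is within the allowance for a round. It includes $x+\omega$, whose potential is within $m\tau$ of that of $x'+\omega$. $\blacksquare$

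**Lemma 12.** Let $(x,x')$ be valid at the end of phase $j$. There is a chain of valid pairs between the states in which $x$ and $x'$ begin level $j+1$. For $j=J$, every state of the chain satisfies the conclusion of Lemma 9.

*Proof.* Let $x$ produce $(G^1,\pi^1)$ and let $x'$ produce $(G^2,\pi^2)$. Put $G^\cup=G^1\cup G^2$. Inspecting the three kinds of neighbors gives the following facts.

- Every component of $x$ lies in a component of $x'$.
- Apart from at most $m+1$ vertices, the states have the same active vertices, and the same dust with the same prizes.
- The vectors $\pi^1$ and $\pi^2$ differ on at most $m+1$ vertices, and $\sum_C|\pi^1(C)-\pi^2(C)|=O(m\tau)$, where $C$ ranges over the components of $x'$.

The chain is
$$(G^1,\pi^1),\quad(G^\cup,\pi^1),\quad\dots,\quad(G^\cup,\pi^2),\quad(G^2,\pi^2).$$
The first state carries the record of $x$, and all others carry that of $x'$. In the middle, the prizes move along the segment from $\pi^1$ to $\pi^2$ in steps of $\ell_1$-length at most $\tau_j$. The two outer links are of kind (b), and the inner links are of kind (c).

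*Soundness.* Repeat the calculation after Definition 2. There are three sources of discrepancy.

1. At most $Rm$ vertex coverings are repeats. Each overcounts at most $\tau$ in (1).
2. If the phase began with a pair of kind (c), purchases may have been priced with the other prize vector. This contributes at most $\tau$ more.
3. The intermediate states use roads, bridges and prizes produced by $x$. By the facts above, these need $O(\tau)$ extra prize on each of at most $m+1$ vertices, and $O(m\tau)$ extra over all components.

Adding these amounts to $\xi$ gives (S1)–(S3), with $\xi(V)=O_\varepsilon(\tau)$.

*Witnesses.* Lemma 8 applies to both $x$ and $x'$. Its proof uses only the credits and the rule for building the next instance. The two resulting witnesses serve the two outer links.

For an inner link, start with the witness of $x$, and consider a component $C$ of $x'$ on which $\pi^1\ne\pi^2$. All vertices of $C$ are at distance 0 in $G^\cup$. If the witness has an item in $C$, replace its items in $C$ by all vertices of $C$ whose prize is at least $\sigma_{j+1}$ in both states of the link. Each claims the smaller of its two prizes. Since $\sigma_{j+1}=\varepsilon\tau$, the total loss is $O_\varepsilon(\tau)$.

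Finally, the lower bound in Lemma 9 on the prize at distance 0 from a net vertex is preserved by adding edges and by taking convex combinations of prizes. For $j=J$, the supports of both $\pi^1$ and $\pi^2$ are at distance 0 from $r$ in $G^\cup$. $\blacksquare$

### 4.2 Walking Through the Recovery

Unpacking is deterministic, so from now on $f\in\{0,1\}$. It depends only on the current graph and the recorded purchases. All levels in this subsection are sound. For connected subgraphs $F,F'\ni r$ of $G_j$, let
$$\mu_j(F,F')=\min\{\pi_j(F),\pi_j(F')\}-\operatorname{len}(F\cup F').$$
Two plans are neighbors if one is the other with at most one edge added.

**Lemma 13.** There is a chain from the plan of $F$ to the plan of $F'$ in which every consecutive pair has margin at least $\mu_{j+1}(F,F')-O(m\tau)$. The same holds when $F=F'$ and the second plan is formed from a record that has one extra purchase in phase $j$.

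*Proof.* We go from the plan of $F$ to the plan of $F\cup F'$. The other half is symmetric.

Add the edges of $F'\setminus F$ one at a time, keeping the graph connected and skipping cluster edges. Whenever one of them reaches a new component, add that component's purchases before continuing. Add them edge by edge in a connected order, completing each purchase before starting the next.

In each link, all components meeting $F$ are complete, and at most one component is incomplete. By (S2), the complete components pay for their purchases and for their terms in $\operatorname{br}$, and they leave at least $\pi_{j+1}(F)$. By (S3), the completed purchases of the incomplete component are paid for by its own vertices. Its current purchase and its term in $\operatorname{br}$ cost at most $(m+1)\tau$. All other edges lie in $F\cup F'$.

For the second statement, the second plan adds at most the extra purchase and the components it joins. Add these in the same way. Account with the soundness of the smaller record, leaving the extra purchase unpaid. $\blacksquare$

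**Lemma 14.** Given straddling neighboring plans $H\subseteq H'$, we can find in polynomial time straddling connected subgraphs $F,F'\ni r$ of $G_j$ with
$$\mu_j(F,F')\ge\operatorname{mar}(H,H')-O_\varepsilon(\tau).$$

*Proof.* A recovery state consists of one of the two plans, a stage counter and a set of *actions*. An action is an opening, a move, or the purchase of all the material of a road. Two states are neighbors if their action sets differ in $O_\varepsilon(1)$ actions. The constant may grow from stage to stage, which is harmless because there are $O_\varepsilon(1)$ stages.

The *union* $y$ of neighbors $x,x'$ has the larger plan and the actions of both. If the plans differ by a road, $y$ also opens both its end blocks and buys all its material. The lag of $y$ is at most that of either state.

Let $B$ and $B'$ be the actions taken next by $x$ and $x'$. Each chain begins with $x+B,\ y+B$ and ends with $y+B',\ x'+B'$.

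*First and last stages.* Add the actions of $B'$ one at a time, then remove those of $B\setminus B'$. Every state contains $B$ or $B'$. So after the first stage its lag is at most $\nu(m+1)$, and after the last stage its graph is connected.

*Batches.* Only $O_\varepsilon(1)$ blocks and dust vertices are finished or used in $y$ but not in $x$, and at most two blocks have merged. The footprints in $B$ are disjoint. So all but $O_\varepsilon(1)$ moves of $B$ form a batch of $y$.

Extend this batch, one move at a time, to a maximal batch $B_1$ of $y$. Then drop the exceptional moves of $B$. Obtain $B_1'$ from $B'$ in the same way.

To pass from $B_1$ to $B_1'$, repeat the following step.

1. Add a move of $B_1'$ that is not yet present.
2. Delete the at most $m+1$ moves that conflict with it.
3. Extend to a maximal batch.

By the previous maximality, each move added in the extension contains a freed footprint element, so there are at most $(m+1)^2$ of them. Moves of $B'_1$ are never deleted, so the process ends at $B_1'$.

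Every state of this chain contains $x+B$, contains $x'+B'$, or is $y$ plus a maximal batch. So its lag has decreased as required.

*Accounting.* Throughout, every finished block and used vertex is connected to an opened block. All but $O_\varepsilon(1)$ moves lie on distinct roads and have disjoint footprints. At most $2n_b/\nu+O_\varepsilon(1)$ blocks are opened. The number of roads bought in full is at most twice this, up to an additive $O_\varepsilon(1)$.

Let $F,F'$ be the graphs of the final straddling pair. Let $\mathcal M$ consist of the moves common to both states, omitting the exceptional ones. Every block is opened or is the head of a move. So Lemma 3 applies with $F^+=F\cup F'$, once to $F$ and once to $F'$. $\blacksquare$

### 4.3 Finding the Approximation Factor

**Theorem 15.** For every fixed $\varepsilon>0$, there is a randomized polynomial-time algorithm for Quota Tree, and hence for $k$-MST, that returns a feasible tree of cost at most $(1+1/e+\varepsilon)\,\mathrm{OPT}$ with high probability.

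*Proof.* Make the right guesses, including a shift satisfying (6). Let
$$\eta_j=\frac1{100R(J-j+1)^2}.$$
With polynomially many samples, all our estimates of $f$ are accurate to within $\eta_0$, with high probability.

*The first pair.* Raise the multipliers $\lambda_v$ from 0 to $4c^*$, cycling through the vertices in equal steps of size at most $\tau_0/w(V)$. This gives a chain of initial states with links of kind (c).

At its last state, (7) holds with probability at least $0.9$. Since weights are integers and $\beta+41\varepsilon<2$, this forces weight at least $k$. So $f\ge0.9$ there.

If the estimate at the first state is at least $1/2$, run Algorithm 1 from that state. With probability at least $1/3$ its output is feasible and satisfies (7) with $\pi=0$, and we are done.

Otherwise, label states low or high according to whether their estimate is below $1/2$. Binary search finds a low state next to a high one. Let $\lambda$ be the least multiplier in these two states. They have a common witness of value
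$$\Phi_0\ge\lambda k+\Lambda|N|-\beta c(T^*).$$

*The phases.* We maintain $f\le1/2+\theta$ for the low state and $f\ge1/2-\theta$ for the high state, starting with $\theta=\eta_0$.

The expected value of $f$ after a round equals its value before. By Markov's inequality, a round from the low state gives $f\le1/2+\theta+\eta_j$ with probability at least $\eta_j$. Resample that round until its estimate is at most $1/2+\theta+2\eta_j$. Treat the high state symmetrically, and increase $\theta$ by $3\eta_j$. Then search the chain of Lemma 11, keeping the labels of its ends. At the end of a phase, search the chain of Lemma 12. In total $\theta$ stays below $1/4$.

The two resampled rounds are independent, and each is conditioned on an event of probability at least $\eta_j/2$. This multiplies the failure probability in Lemma 11 by at most $4/\eta_j^2$. The total failure probability is at most
$$\sum_{j\le J}O_\varepsilon\!\left(\frac{(J-j+1)^4}{K2^{J-j}}\right)=O_\varepsilon(1/K),$$
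which is below $0.1$ for large $K$.

We thus reach a valid straddling pair $(x,x')$ at level $J+1$. It is of kind (b), because the outputs of a pair of kind (c) would be equal. Its zero-length graphs satisfy $F\subseteq F'$. By validity, Lemma 12 and (6),
$$\mu_{J+1}(F,F')\ge\Phi_0-40\varepsilon\,c(T^*)-O_\varepsilon(K\bar\tau).$$

*The recovery.* Consider the execution that unpacks $F$ using the record of $x'$. Its outcome differs from that of $x'$ or from that of $x$.

If it differs from $x'$, then $F$ and $F'$ straddle under the record of $x'$. Apply Lemmas 13 and 14 at levels $J,\dots,0$.

If it differs from $x$, the two records differ by one purchase, in some phase $j$. The two executions coincide until they form the plan at level $j$, and up to that point Lemma 3 applies with the soundness of $x$. Use the second statement of Lemma 13, and continue with Lemmas 14 and 13 as before.

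In both cases level $j$ loses $O_\varepsilon(\tau_j)$. We end with connected subgraphs $F,F'\ni r$ of $G_0$ such that $w(F)<k\le w(F')$, after renaming, and
$$\pi_0(F)-c(F\cup F')\ \ge\ \lambda k+\Lambda|N|-(\beta+40\varepsilon)\,c(T^*)-O_\varepsilon(K\bar\tau).$$
Since $w(F)<k$, we have $\pi_0(F)\le\lambda k+\Lambda|N|+O(\bar\tau)$. For small $\kappa$, it follows that
$$c(F\cup F')\le(\beta+41\varepsilon)\,c(T^*).$$
A spanning tree of $F\cup F'$, with dangling subdivision vertices removed, is a feasible solution.

There are $O(\log n)$ stages. Each needs polynomially many evaluations of $f$, in expectation in the case of resampling. We run every guess repeatedly with a polynomial time limit, return the cheapest feasible tree, and rescale $\varepsilon$. $\blacksquare$

## 5 Necessities in Our Algorithm

This section is informal and is not used in the proofs.

Both vectors in Lemma 1 matter. Take a long path with a unit pendant edge after every $1/(e-1)$ units of length, and put large prizes at the tips. When few tips are unconnected, each pays for its own edge, one path segment and a neighbor's edge. When most are unconnected, it is better to buy the whole path and let each tip pay only for its own edge. Combining these two strategies as in Lemma 1 gives exactly $1+1/e$ on this tree, so a better constant needs a finer argument.

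Roads are needed because dust that cannot pay for a tree at one scale may still be worth collecting when a longer edge passes nearby. An LMP algorithm cannot afford to discard that prize. Bridges return the fees, which is why a piece of $T^*$ is charged once for its fee and not again for the gap above it.

The search must continue through the recovery, because two roads may claim the same dust. The number of vertices in a solution is therefore unknown until the last level is unpacked.

We do not know whether $1+1/e$ is the best possible factor, or whether the algorithm can be derandomized.

## Appendix A: Proof of the Variance Bound

*Proof of Lemma 6.* We use the Efron–Stein inequality [20]. If $X$ is a function of independent random variables, and $X^{(i)}$ is obtained by resampling the $i$th of them, then
$$\operatorname{Var}X\le\tfrac12\sum_i\mathbb E\bigl(X-X^{(i)}\bigr)^2.$$
Our variables are the columns' pairs (sampled or not, time).

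Resampling the pair of $Y$ affects only the term of $Y$ and the terms of bought columns that meet $Y$. Bought columns of one round are disjoint, so at most $2m+1$ terms change. Hence $X$ changes by at most $(2m+1)m\tau$.

It changes at all only if two independent events occur.

- The column $Y$ is sampled in one of the two outcomes. This has probability at most $2\delta z_Y$.
- The column $Y$ contains an item, or meets another sampled column that contains an item.

The columns containing items have total $z$-value at most $2|I|$. So at most $2\delta|I|$ of them are sampled in expectation, and each meets columns of total $z$-value at most $2m$. Therefore
$$\operatorname{Var}X\le(2m+1)^2m^2\tau^2\cdot\delta\,(2|I|+4m\delta|I|)=O_\varepsilon(\tau^2|I|).$$
If $I$ is empty, then $X=0$. Otherwise $(\delta^2\tau|I|+K_j\tau)^2\ge4\delta^2K_j\tau^2|I|$, and Chebyshev's inequality gives the claim. $\blacksquare$
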